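# Higher redshift for compact Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rognes predicted that, for a compact Lie group $G$ of rank $r$, the homotopy fixed points and Tate construction of $G\otimes R$ have chromatic height $r$ more than that of $R$. This is known for tori. We prove it for every compact Lie group and every prime when $R$ is $\mathbb F_p$, $\mathbb Z_p$, or an iterated algebraic $K$-theory spectrum of these. We also show that it fails for $p$-torsion-free perfectoid rings whenever the identity component of $G$ is nonabelian.

## 1. Introduction

Fix a prime $p$. Everything is $p$-local, rings are $\mathbb E_\infty$-rings, and actions on spectra are Borel actions unless stated otherwise. By Hahn [Ha], a $K(h)$-acyclic ring is $K(h+1)$-acyclic. The *height* $\operatorname{ht}R$ is the supremum of the $h\ge0$ with $K(h)_*R\neq0$, and is $-1$ if there are none.

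For a space $P$, let $\Lambda_PR$ be the tensor of $R$ with $P$ in rings. Thus $\Lambda_{S^1}R=THH(R)$, and $\Lambda_GR$ is the free ring with $G$-action on $R$.

In the section "Higher redshift" of [Ro], Rognes predicted that passing from $R$ to $(\Lambda_GR)^{hG}$ or $(\Lambda_GR)^{tG}$ turns $v_h$-periodicity into $v_{h+r}$-periodicity. He reported tests for $R=\mathbb F_p$, with $G$ a small torus, $S^3$ or $SO(3)$. As in [Fa, Z1, Z2], we read this as a statement about heights.

**Previous results.** These concern tori.

- Veen [Ve] showed that $v_{r-1}$ is nonzero in $k(r-1)_*(\Lambda_{T^r}\mathbb F_p)^{hT^r}$ for $p\geq5$, $r\le p$, and for $p=3$, $r\le2$. Fang [Fa] extended this to several other rings.
- Zha [Z1] proved that $(\Lambda_{T^r}\mathbb F_p)^{hT^r}$ has height $r-1$ for all $p$ and $r$.
- Zha [Z2] proved that $\operatorname{ht}(\Lambda_{T^r}R)^{hT^r}=\operatorname{ht}R+r$ for connective $R$ of nonzero height, and for connective $R$ of height $0$ with $(\pi_0R)^\wedge_p[1/p]\ne0$.

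For a maximal torus $T\subset G$, the ring map $\Lambda_TR\to\Lambda_GR$ gives only upper bounds on heights. So these results give no lower bound for nonabelian groups.

**New results.** Let $G$ be a compact Lie group of rank $r\geq1$.

**Theorem A.** *Let $R$ be a nonzero connective ring of height $-1$, or $\mathbb Z_{(p)}$, or $\mathbb Z_p$, or a ring obtained from one of these by iterating connective algebraic $K$-theory. Then*
$$\operatorname{ht}(\Lambda_GR)^{hG}=\operatorname{ht}(\Lambda_GR)^{tG}=\operatorname{ht}R+r .$$
*In particular, for $R=\mathbb F_p$ both heights are $r-1$.*

**Theorem B.** *Let $R$ be a nonzero $p$-torsion-free perfectoid ring, such as $\mathcal O_{\mathbb C_p}$. If the identity component of $G$ is nonabelian, then*
$$\operatorname{ht}(\Lambda_GR)^{hG}=\operatorname{ht}(\Lambda_GR)^{tG}=r-1 .$$

In Theorem B the ring $R$ has height $0$, and a torus of rank $r$ gives height $r$ by [Z2]. So Rognes' prediction holds for all $G$ for the ring on which he tested it. It fails for other rings, even ones for which it holds for every torus. We do not decide it for all rings of positive height, for example $ku$.

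**Method.** The key idea comes from [ABGHLM]: regard $\Lambda_GR$ as a multiplicative norm, and compute its geometric fixed points by a diagonal isomorphism. We apply this to the norm of $\mathbb S$ relative to $\mathbb S[s]$. That norm is a sum of symmetric powers of spaces, and the diagonal divides the exponent by the order of the subgroup. This gain exceeds the cost of the obstruction theory in Lemma 3.2, which does not depend on $\dim G$.

Testing against a Tate construction of Lubin–Tate theory with its residual action is an idea of Yuan [Yu]. The filtration in §5 is modelled on the Nygaard filtration [BMS]. Lemma 3.2 is in the spirit of Burklund [Bu]. The proofs do not use [Z1, Z2].

## 2. The upper bound

A ring map $X\to X'$ gives $\operatorname{ht}X'\le\operatorname{ht}X$.

**Lemma 2.1.** *Let $X$ be a ring with $G$-action, and let $T\subset G$ be a maximal torus, of rank $r$. Then $\operatorname{ht}X^{hG}\le\operatorname{ht}X^{hT}\le\operatorname{ht}X+r$.*

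*Proof.* For a circle action there are ring maps $K(X)\to THH(X)^{hS^1}\to X^{hS^1}$. By [CMNN, Theorem A] and [LMMT, Lemma 2.3], $\operatorname{ht}K(X)\le\operatorname{ht}X+1$. Induction on $r$ gives the second inequality.

Next let a finite group $W$ act on a $K(h)$-acyclic ring $D$. By the norm diagonal [HHR, B.209], the geometric fixed points of the genuine $W$-spectrum $N_e^WD$ are smash powers of $D$. They are $K(h)$-acyclic, hence so is $(N_e^WD)^W$. This ring maps to $D^{hW}$, so $\operatorname{ht}D^{hW}\le\operatorname{ht}D$.

For the normalizer $N$ of $T$, this gives $\operatorname{ht}X^{hN}\le\operatorname{ht}X^{hT}$. Since $\chi(G/N)=1$, the Becker–Gottlieb transfer makes $X^{hG}$ a retract of $X^{hN}$. ∎

## 3. Norms and symmetric powers

For a pointed space $Z$, let $\operatorname{Sym}^wZ=Z^{\wedge w}/\Sigma_w$ be the strict orbit space. Consider the graded ring
$$\operatorname{Sym}(Z)=\bigoplus_{w\ge0}\Sigma^\infty\operatorname{Sym}^wZ .$$
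The functor $\operatorname{Sym}$ preserves sifted colimits and takes wedges to tensor products, so it preserves all colimits. We have $\operatorname{Sym}(*)=\mathbb S$ and $\operatorname{Sym}(S^0)=\mathbb S[s]=\Sigma^\infty_+\mathbb N$, with $s$ of weight $1$. The right adjoint of $\operatorname{Sym}$ is therefore
$$\mathbb A(D)=\operatorname{Map}_{\mathbb N\text{-graded rings}}(\mathbb S[s],D).$$
This space is pointed by the map $0$ that factors through $\mathbb S$.

For a space $P$, let $\tilde P$ be the cofibre of $P_+\to S^0$. It has two cone points, $o$ and the base point $\infty$. The point $(o,\dots,o)$ gives a map $S^0\to\operatorname{Sym}^w\tilde P$, which we call the unit.

The space $\tilde P$ is the tensor of $*$ with $P$ in pointed spaces under $S^0$. Hence $\operatorname{Sym}(\tilde P)$ is the tensor of $\mathbb S$ with $P$ in graded $\mathbb S[s]$-algebras, naturally in $P$.

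**Proposition 3.1.** *Let $\cdots\to Y^1\to Y^0=Y^{-1}=\cdots$ be a filtered ring, and let $R\to Y^0/Y^1$ be a ring map. For every $G$-space $P$ and $j\ge1$, there is an equivariant unit-preserving map of spectra*
$$\Lambda_PR\longrightarrow (Y^0/Y^j)\otimes\Sigma^\infty\operatorname{Sym}^{j-1}\tilde P,$$
*where $G$ acts trivially on $Y$.*

*Proof.* Identify filtered spectra with $\mathbb Z$-graded $\mathbb S[s]$-modules, placing $Y^i$ in weight $-i$ [L1, §3.1]. Then $\operatorname{gr}Y=Y\otimes_{\mathbb S[s]}\mathbb S$. By base change, the tensor of $\operatorname{gr}Y$ with $P$ in $Y$-algebras is $Y\otimes_{\mathbb S[s]}\operatorname{Sym}(\tilde P)$. Its weight zero part therefore receives an equivariant ring map from $\Lambda_PR$.

Now map $Y$ to the filtered spectrum that equals $Y^0/Y^j$ in filtrations $\le j-1$ and zero above. This is the free $\mathbb S[s]$-module on $Y^0/Y^j$ in weight $1-j$. Tensor with $\operatorname{Sym}(\tilde P)$ and take weight zero. ∎

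Let $\mathbb S[\sigma]$ be an ungraded copy of $\Sigma^\infty_+\mathbb N$, and put
$$\ell(w)=\sum_{i\ge0}\lfloor w/p^i\rfloor .$$

**Lemma 3.2.** *Let a compact Lie group $H$ act on an $\mathbb S[\sigma]$-algebra $D$ and on a space $Q$. Suppose that $\sigma=0$ in $\pi_0(D^Q)^{hH}$. Then for every $w$ there is an equivariant map $\Sigma^\infty\operatorname{Sym}^w\tilde Q\to D$ taking the unit to $\sigma^{\ell(w)}\in\pi_0D^{hH}$.*

*Proof.* For a superadditive function $f\colon\mathbb N\to\mathbb N$, let $M_f$ be the monoid of monomials $\sigma^as^w$ with $w\ge0$ and $a\ge-f(w)$, graded by $w$. For an $\mathbb S[\sigma]$-algebra $C$, put
$$C_f=C\otimes_{\mathbb S[\sigma]}\mathbb S[M_f].$$
Each weight of $C_f$ is a copy of $C$, in which $s^w$ corresponds to $\sigma^{f(w)}$. The monomial $s$ gives a point $s\in\mathbb A(C_f)$.

*Claim: if $\sigma=0$ in $\pi_0C$, then $s$ lies in the component of $0$ in $\mathbb A(C_\ell)$.*

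For a graded ring $X$, let $X_{\le j}$ be its truncation to weights $\le j$. Then $\mathbb A(X)=\lim_j\mathbb A(X_{\le j})$. The pullback $X_{\le j}\times_{X_{\le j-1}}\mathbb S$ is the trivial square-zero extension of $\mathbb S$ by the weight $j$ part $X(j)$. So the fibre of $\mathbb A(X_{\le j})\to\mathbb A(X_{\le j-1})$ over $0$ is naturally $\operatorname{Map}(L_j,X(j))$, where $L_j$ is the weight $j$ part of the derived indecomposables of $\mathbb S[s]$.

Indecomposables are computed by stabilization [BM], and the $k$-fold suspension of the augmented ring $\mathbb S[s]$ is $\operatorname{Sym}(S^k)$. Hence
$$L_j=\operatorname*{colim}_k\Sigma^{-k}\Sigma^\infty\operatorname{Sym}^jS^k=SP^j(\mathbb S)/SP^{j-1}(\mathbb S).$$
By Nakaoka [Na], this spectrum is $p$-locally zero unless $j$ is a power of $p$.

Put $\ell_j(w)=\sum_{p^i\le j}\lfloor w/p^i\rfloor$, so that $(C_{\ell_j})_{\le j}=(C_\ell)_{\le j}$. We construct compatible paths $\gamma_j$ from $s$ to $0$ in $\mathbb A((C_\ell)_{\le j})$. For $j=0$ this space is contractible.

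Given $\gamma_{j-1}$, the pair $(s,\gamma_{j-1})$ is a point of the fibre above. Its class in $[L_j,C]$ is the obstruction to finding $\gamma_j$. If $j$ is not a power of $p$, this group is zero. If $j$ is a power of $p$, the map $C_{\ell_{j-1}}\to C_{\ell_j}$ is an equivalence in weights $<j$ and multiplication by $\sigma$ in weight $j$. Both $s$ and $\gamma_{j-1}$ come from $C_{\ell_{j-1}}$. So the obstruction is a multiple of $\sigma$, and it vanishes. This proves the claim.

Apply the claim to $C=(D^Q)^{hH}$. Then $\mathbb A(C_\ell)=\operatorname{Map}(Q,\mathbb A(D_\ell))^{hH}$. A path from $s$ to $0$ in this space is an equivariant pointed map $\tilde Q\to\mathbb A(D_\ell)$ with $o\mapsto s$. Its adjoint is an equivariant $\mathbb S[s]$-algebra map $\operatorname{Sym}(\tilde Q)\to D_\ell$. Take weight $w$. ∎

The next lemma is the norm diagonal for $\operatorname{Sym}(\tilde P)$.

**Lemma 3.3.** *Let a torus $T$ act freely and smoothly on a closed manifold $P$, and let $A\subset T$ be finite. Then $\operatorname{Sym}^W\tilde P$ has the equivariant homotopy type of a finite $T$-CW complex. There is a unit-preserving $T/A$-homeomorphism*
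$$\operatorname{Sym}^{\lfloor W/|A|\rfloor}\widetilde{P/A}\;\cong\;(\operatorname{Sym}^W\tilde P)^A .$$

*Proof.* Filter by the number of points different from $o$. The quotients are $(P^w_+\wedge S^w)/\Sigma_w$ for $w\le W$, with $\Sigma_w$ permuting the coordinates of both factors. They are finite $T$-CW complexes by Illman's theorem [Il], applied to $T\times\Sigma_w$.

A point of $\operatorname{Sym}^W\tilde P$ other than the base point is a multiset of size $W$ in $\tilde P\setminus\{\infty\}$. It is $A$-fixed exactly when it is a sum of free orbits and copies of $o$. So replace each point of $\widetilde{P/A}=\tilde P/A$ by the sum of the $A$-translates of a lift, and pad with copies of $o$. This is a continuous bijection of compact Hausdorff spaces. ∎

## 4. A test ring

In §§4–5, fix $m\ge1$ and put
$$n=m+1,\qquad d=p^m-1,\qquad T=(S^1)^n,\qquad A=T[p],\qquad T'=T/A .$$
Let $P$ be a nonempty closed manifold with a free smooth $T$-action.

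Let $E$ be the Lubin–Tate theory of the height $m$ Honda formal group over $\mathbb F_p$. Write $\pi_*E=E_0[u^{\pm1}]$, with $|u|=2$ and maximal ideal $\mathfrak m=(p,u_1,\dots,u_{m-1})\subset E_0$. Put $e=\tau_{\ge0}E$, and let $\bar e=e/\mathfrak m$ be the iterated cofibre. Then $\pi_*\bar e=\mathbb F_p[u]$, and $\bar e[u^{-1}]$ is a sum of shifts of $K(m)$.

For a nonzero homogeneous $a\in\pi_*e$, multiplication by $a$ is null on the $e$-module $e/a$, because $\pi_*(e/a)$ is even. Hence:

**(4.1)** Each of $p,u_1,\dots,u_{m-1},u^c$ acts null-homotopically on the $e$-module $\bar e/u^c$.

Choose a coordinate $y$ over $E_0$ with $[p]_E(y)\equiv y^{p^m}\bmod\mathfrak m$, and normalize $u$ so that $x=u^{-1}y$ is a complex orientation. It lifts to $e$, with $p$-series
$$[p](x)=u^{-1}[p]_E(ux)\equiv u^dx^{p^m}\pmod{\mathfrak m}.\tag{4.2}$$

Let $x_\chi\in\pi_{-2}e^{hT}$ be the Euler class of a character $\chi$, and let $x_1,\dots,x_n$ be those of the coordinate characters. Let $\Delta$ be the multiplicative set generated by the $x_\chi$ with $\chi|_A\ne1$. The coordinate Euler classes $t_1,\dots,t_n$ of $T'$ pull back to $[p](x_1),\dots,[p](x_n)$.

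We use the following standard consequences of the Thom isomorphism. If $N$ is an $e$-module with $T'$-action, then $N^{hT'}$ is $(t_1,\dots,t_n)$-complete. Also $N^{hT'}/t_1=N^{hT''}$, where $T''$ is the kernel of the first character. Iterating gives $N^{hT'}/(t_1,\dots,t_n)=N$.

Let $\mathcal E=\bigoplus_{j\in\mathbb Z}\tau_{\ge2j}E$ be the Rees algebra of the Whitehead filtration, with its grading forgotten. It is an algebra over $\mathbb S[z]=\Sigma^\infty_+\mathbb N$ and over $e$, and it contains $e$ as an $e$-module summand. Its homotopy is
$$\pi_*\mathcal E=E_0[z,\tilde u^{\pm1}],\qquad u=z\tilde u .$$
Put $\sigma=z^d$. For an $\mathcal E$-module $M$ with trivial $T$-action, define
$$\Phi M=M^{hA}[\Delta^{-1}],$$
with its residual $T'$-action. Write $\Phi$ for the ring $\Phi\mathcal E$.

**Lemma 4.1.** *We have $p=\sigma=0$ in $\pi_0\Phi$, and $\sigma=0$ in $\pi_0(\Phi^{P/A})^{hT'}$.*

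*Proof.* By Weierstrass preparation, $[p]_E(y)$ is a unit times a monic polynomial $g(y)$ of degree $p^m$ with $g(0)=0$. So $[p](x)$ is a unit times the polynomial $u^{-1}g(ux)$. Its leading coefficient is $u^d$, and its linear coefficient is a unit times $p$.

In $\pi_*\Phi$, every $x_\chi$ is a root of this polynomial. Choose $p^n$ characters with distinct restrictions to $A$. Each difference $x_\chi-x_{\chi'}$ is a unit times $x_{\chi/\chi'}$, so it is invertible. Since $p^n>p^m$, the Vandermonde determinant shows that all coefficients vanish. Thus $p=u^d=0$, and so $\sigma=0$.

Let $T$ act on $\mathcal E^{hA}$ through $T'$. Then $(\mathcal E^{hA})^{hT}=\mathcal E^{B(T\times_{T'}T)}$. The homomorphism $T\times_{T'}T\to A$, $(a,b)\mapsto ab^{-1}$, gives an $\mathcal E$-algebra section of $(\mathcal E^{hA})^{hT}\to\mathcal E^{hA}$.

The resulting map $\mathcal E^{hA}\to\Phi^{hT}$ inverts $\Delta$, since units of $\Phi^{hT}$ are detected in $\Phi$. We obtain $\mathcal E$-algebra maps
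$$\Phi\to\Phi^{hT}\to(\Phi^P)^{hT}=(\Phi^{P/A})^{hT'},$$
and the last assertion follows. ∎

Call an $\mathcal E$-module $M$ *small* if a power of the ideal $(\mathfrak m,z)$ annihilates $\pi_*M$.

**Lemma 4.2.** *If $M$ is small, then $\pi_*M\to\pi_*(\Phi M)^{hT'}$ is injective.*

*Proof.* The map $M^{hT}[\Delta^{-1}]\to(\Phi M)^{hT'}$ is an equivalence modulo $(t_1,\dots,t_n)$, and its target is complete. By (4.2), each $t_i$ acts nilpotently on $\pi_*M^{hT}=(\pi_*M)[[x_1,\dots,x_n]]$. So the source is complete too, and the map is an equivalence.

A character that is nontrivial on $A$ is a prime-to-$p$ power of a primitive character. Its Euler class is therefore a unit times a coordinate, for a suitable basis of $T$. Hence $\Delta$ acts injectively on $\pi_*M^{hT}$, which contains $\pi_*M$. ∎

## 5. Two estimates

The first estimate bounds how much is lost in a symmetric power.

**Proposition 5.1.** *Let $M$ be small, let $W\ge0$, and put $w=\lfloor W/p^n\rfloor$. If $\alpha\in\pi_*M$ maps to zero under the unit in*
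$$\pi_*(M\otimes\operatorname{Sym}^W\tilde P)^{hT}[\Delta^{-1}],$$
*then $\sigma^{\ell(w)}\alpha=0$.*

*Proof.* Put $Z=\operatorname{Sym}^W\tilde P$. By Lemma 3.3, $Z/Z^A$ is built from finitely many cells of type $T/H$ with $A\not\subset H$. For each such $H$, some character is trivial on $H$ and nontrivial on $A$. Its Euler class acts by zero on $(M\otimes T/H_+)^{hT}\simeq\Sigma^{\dim T/H}M^{hH}$. Therefore
$$(M\otimes Z)^{hT}[\Delta^{-1}]\simeq(M\otimes Z^A)^{hT}[\Delta^{-1}]\simeq(M^{hA}\otimes Z^A)^{hT'}[\Delta^{-1}].$$
The second equivalence uses that $Z^A$ is finite.

By Lemma 3.3, $Z^A=\operatorname{Sym}^w\widetilde{P/A}$. Lemmas 3.2 and 4.1 give a $T'$-map $\Sigma^\infty Z^A\to\Phi$ taking the unit to $\sigma^{\ell(w)}$. It induces an $\mathcal E^{hT}$-linear map
$$(M^{hA}\otimes Z^A)^{hT'}\to(\Phi M)^{hT'},$$
on whose target $\Delta$ acts invertibly. This map sends the image of $\alpha$ to $\sigma^{\ell(w)}\alpha$. Apply Lemma 4.2. ∎

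The second estimate supplies a filtered ring in which the powers of $u$ have low filtration. Put
$$B=\Phi^{hT'},\qquad B^j=(\tau_{\ge2j}\Phi)^{hT'},\qquad Y^j=\tau_{\ge0}B^j .$$
These constructions are lax symmetric monoidal, so $Y$ is a filtered ring. For $j\le0$ we have $Y^j=\tau_{\ge0}B$.

**Proposition 5.2.**

(a) *There is a ring map $\mathbb F_p\to Y^0/Y^1$.*

(b) *If $0\le ip^m<dj$, then $u^i\ne0$ in $\pi_{2i}(\bar e\otimes Y^0/Y^j)$.*

*Proof.* (a) We have $B^0/B^1=(\tau_{[0,1]}\Phi)^{hT'}$. This spectrum is $1$-truncated, and its $\pi_0$ embeds in $\pi_0\Phi$ because $BT'$ is simply connected. So $Y^0/Y^1$ is connective and $1$-truncated, and its $\pi_0$ embeds in $\pi_0\Phi$. By Lemma 4.1, $p=0$ there.

It remains to check that the free ring $\mathbb S/\!\!/p$ with $p=0$ has $1$-truncation $\mathbb F_p$. The map $\mathbb S/p\to\mathbb S/\!\!/p$ has $2$-connective cofibre. So $\pi_0(\mathbb S/\!\!/p)=\mathbb F_p$, and $\pi_1(\mathbb S/\!\!/p)$ is a quotient of $\pi_1\mathbb S$. By the Hopkins–Mahowald theorem [MNN], the unit of a ring with $p=0$ factors through $\mathbb F_p$ as a map of spectra. Hence $\pi_1(\mathbb S/\!\!/p)=0$.

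(b) Put $b=j-i$. The hypothesis says that $i<db$, so $b\ge1$. Suppose that $u^i=0$. Then $u^i\in\pi_{2i}(\bar e\otimes_eB)$ lifts to $\bar e\otimes_eB^j$.

For $2\le k\le n$, the element $c_k=(x_k/x_1)^{p^m}$ lies in $\pi_0B=\pi_0B^0$. Put $f_k=t_k-c_kt_1\in\pi_{-2}B^0$. For a $B^0$-module $N$, write
$$\operatorname{Kos}(N)=N/(t_1^b,f_2,\dots,f_n).$$

The module $B^j/t_1$ is a module over the ring $(\tau_{\ge0}\Phi)^{hT''}$, in which $f_k=t_k$. Hence $B^j/(t_1,f_2,\dots,f_n)\simeq\tau_{\ge2j}\Phi$. It follows that $\operatorname{Kos}(B^j)$ is an iterated extension of the spectra $\Sigma^{-2a}\tau_{\ge2j}\Phi$ for $0\le a<b$. It is therefore $(2i+2)$-connective, and so is $\bar e\otimes_e\operatorname{Kos}(B^j)$. Consequently $u^i$ maps to zero in $\pi_{2i}\operatorname{Kos}(N)$, where
$$N=(\bar e/u^{db})\otimes_eB .$$

On the other hand, (4.2) gives $f_k\in\mathfrak m\,\pi_*B$ and $t_1^b\in(\mathfrak m,u^{db})\pi_*B$. By (4.1), these elements act null-homotopically on the $B$-module $N$. So $N\to\operatorname{Kos}(N)$ is split injective.

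Finally, $N=(\Phi M)^{hT'}$ for the small module $M=(\bar e/u^{db})\otimes_e\mathcal E$. Since $i<db$, we have $u^i\ne0$ in $\pi_*M$. By Lemma 4.2, $u^i\ne0$ in $\pi_*N$. This is a contradiction. ∎

**Theorem 5.3.** *Every power of $u$ has nonzero image in $\pi_*(\bar e\otimes\Lambda_P\mathbb F_p)^{hT}[\Delta^{-1}]$.*

*Proof.* Suppose that $u^c$ has zero image. For $k\ge0$, put
$$j=p^{n+k},\qquad i=dp^{k+1}-1,\qquad M=\big((\bar e/u^{i+1})\otimes_e\mathcal E\big)\otimes Y^0/Y^j .$$
The module $M$ is small by (4.1).

Since $ip^m<dj$, Proposition 5.2(b) gives $u^i\ne0$ in $\bar e\otimes Y^0/Y^j$. This remains true modulo $u^{i+1}$, because $Y^0/Y^j$ is connective. Since $e$ is a summand of $\mathcal E$, we get $u^i\ne0$ in $\pi_*M$.

By Propositions 3.1 and 5.2(a), $u^c$ maps to zero in $(M\otimes\operatorname{Sym}^{j-1}\tilde P)^{hT}[\Delta^{-1}]$. Here $\lfloor(j-1)/p^n\rfloor=p^k-1$. Proposition 5.1 gives $u^{c+d\ell(p^k-1)}=0$ in $\pi_*M$, so
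$$c+d\,\ell(p^k-1)\ge dp^{k+1}.$$
But
$$\ell(p^k-1)=\sum_{a=0}^k(p^a-1)\le p^{k+1}-k-2 .$$
Thus $c\ge d(k+2)$ for every $k$, which is impossible. ∎

## 6. Proof of Theorem A

The device of adding extra circles to change the input ring appears in [Fa], where it is credited to Rognes.

**Proposition 6.1.** *Let $R$ be a connective ring with a ring map $R\to(\Lambda_{T^a}\kappa)^{hT^a}$, where $a\ge0$ and $\kappa$ is a perfect field of characteristic $p$. If $G$ has rank $r\ge1$, then*
$$\operatorname{ht}(\Lambda_GR)^{hG}\ge\operatorname{ht}(\Lambda_GR)^{tG}\ge r+a-1 .$$

*Proof.* Let $T_0\subset G$ be a maximal torus and put $X=\Lambda_GR$. There are ring maps $X^{hG}\to X^{tG}\to X^{tT_0}$, so it suffices to bound the height of $X^{tT_0}$.

Suppose first that $m=r+a-1\ge1$. Put $T=T_0\times T^a$ and $P=G\times T^a$. The hypothesis gives a $T_0$-equivariant ring map $X\to(\Lambda_P\kappa)^{hT^a}$.

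Write $\kappa=\mathbb F_p\otimes\mathbb S_{W(\kappa)}$, using spherical Witt vectors [L2, Example 5.2.7]. The spectrum $\mathbb S_{W(\kappa)}$ is a $p$-completed sum of spheres, with the unit as one summand. Collapsing $P$ to a point in the second factor gives equivariant unit-preserving maps of spectra
$$\Lambda_P\kappa\to\Lambda_P\mathbb F_p\otimes\mathbb S_{W(\kappa)}\to\Lambda_P\mathbb F_p .$$

Let $x_1$ be the Euler class of a coordinate character of $T_0$. By Theorem 5.3, every power of $u$ is nonzero in $(\bar e\otimes X)^{hT_0}[x_1^{-1}]$. The homotopy orbits $(\bar e\otimes X)_{hT_0}$ are connective, so they vanish after inverting $x_1$. Hence
$$(\bar e\otimes X)^{hT_0}[x_1^{-1}]\simeq(\bar e\otimes X)^{tT_0}[x_1^{-1}].$$
The right side receives a map from $\bar e\otimes X^{tT_0}$. So every power of $u$ is nonzero in $\bar e\otimes X^{tT_0}$, and $K(m)_*X^{tT_0}\ne0$.

There remains the case $r=1$, $a=0$, in which we may take $R=\kappa$. Suppose that $X^{hT_0}$ has height $-1$. Then so does $(\Lambda_{G\times S^1}\kappa)^{hT_0}$. By Lemma 2.1, $(\Lambda_{G\times S^1}\kappa)^{h(T_0\times S^1)}$ has height at most $0$. This contradicts the rank two case just proved. So $X^{hT_0}$ is rationally nontrivial. Since $X_{hT_0}$ is rationally trivial, $X^{tT_0}$ is rationally nontrivial too. ∎

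*Proof of Theorem A.* We check that each ring in the statement has, for some $a$, both a map as in Proposition 6.1 and height at most $a-1$.

- A nonzero connective ring of height $-1$ maps to an algebraically closed field of characteristic $p$. Take $a=0$.
- There are ring maps $\mathbb Z_{(p)}\to\mathbb Z_p\to THH(\mathbb F_p)^{hS^1}$ [NS, Corollary IV.4.10]. Take $a=1$.
- If $a$ works for $R$, then $a+1$ works for $K(R)$. The height bound is [CMNN, Theorem A], and the map is $K(R)\to THH(R)^{hS^1}\to(\Lambda_{T^{a+1}}\kappa)^{hT^{a+1}}$.

Proposition 6.1 and Lemma 2.1 now give
$$r+a-1\le\operatorname{ht}(\Lambda_GR)^{tG}\le\operatorname{ht}(\Lambda_GR)^{hG}\le\operatorname{ht}R+r\le r+a-1 .$$
So all these numbers are equal. ∎

## 7. Proof of Theorem B

The ring $R$ maps to a perfect field of characteristic $p$. By Proposition 6.1, both heights are at least $r-1$. It remains to show that $\operatorname{ht}X^{hG}\le r-1$, where $X=\Lambda_GR$.

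The derived subgroup of the identity component of $G$ is nontrivial and has finite fundamental group. So there is a circle $S\subset G$ whose class in $\pi_1G$ has finite order $c$. Let $\iota\colon THH(R)=\Lambda_SR\to X$ be the induced $S$-equivariant map.

Let $\psi^k$ be the Adams operation on $THH(R)$ induced by the $k$-th power map of $S$. The map $\iota\psi^c$ is induced by a null-homotopic loop in $G$. It therefore factors, nonequivariantly, through $R$.

For a ring $D$ with $C_p$-action, the diagonal gives a natural ring map
$$\nu_D\colon D\to(D^{\otimes p})^{tC_p}\to D^{tC_p},$$
where the second map is induced by the counit $\Lambda_{C_p}D\to D$. The cyclotomic Frobenius $\varphi$ is the unique extension of $\nu_{THH(R)}|_R$ that is equivariant for the isomorphism $S\cong S/C_p$ [NS, §IV.2]. We claim that
$$\nu_{THH(R)}=\varphi\psi^p .$$
Both sides are ring maps that are equivariant for the projection $S\to S/C_p$; for the left side this follows from naturality. They agree on $R$, so they agree by the universal property of $\Lambda_SR$. Consequently
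$$\iota^{tC_p}\varphi\psi^{pc}=\nu_X\iota\psi^c\colon THH(R)\to X^{tC_p}$$
factors through $R$.

The targets $THH(R)^{tC_p}$ and $X^{tC_p}$ are $p$-complete [NS, Lemma I.2.9], so we may $p$-complete the source. By [BMS, Theorem 6.1 and Proposition 6.2],
$$\pi_*THH(R;\mathbb Z_p)=R[\mu],\qquad |\mu|=2,$$
and $\varphi(\mu)$ is a unit in $\pi_*THH(R)^{tC_p}$.

For degree reasons, $\mu$ is primitive for the pinch coproduct. So $\psi^k\mu=k\mu$. Since $\pi_2R=0$, the factorization through $R$ gives $pc\cdot\iota^{tC_p}\varphi(\mu)=0$. Hence $pc=0$ in $\pi_0X^{tC_p}$, and this ring has height $-1$.

By Lemma 2.1, $(X^{tC_p})^{h(S/C_p)}$ is $K(1)$-acyclic. It is the $p$-completion of $X^{tS}$ [NS, Lemma II.4.2], so $X^{tS}$ is $K(1)$-acyclic. The spectrum $X_{hS}$ is also $K(1)$-acyclic, because $X$ is a $\mathbb Z$-module. The norm cofibre sequence gives $\operatorname{ht}X^{hS}\le0$.

Choose a maximal torus $T_0\supset S$. By Lemma 2.1,
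$$\operatorname{ht}X^{hG}\le\operatorname{ht}\,(X^{hS})^{h(T_0/S)}\le r-1 .$$
This proves Theorem B. ∎

## References

- [ABGHLM] V. Angeltveit, A. Blumberg, T. Gerhardt, M. Hill, T. Lawson, M. Mandell, *Topological cyclic homology via the norm*, Doc. Math. 23 (2018).
- [BM] M. Basterra, M. Mandell, *Homology and cohomology of $E_\infty$ ring spectra*, Math. Z. 249 (2005).
- [BMS] B. Bhatt, M. Morrow, P. Scholze, *Topological Hochschild homology and integral $p$-adic Hodge theory*, Publ. Math. IHÉS 129 (2019).
- [Bu] R. Burklund, *Multiplicative structures on Moore spectra*, preprint, 2022.
- [CMNN] D. Clausen, A. Mathew, N. Naumann, J. Noel, *Descent and vanishing in chromatic algebraic $K$-theory via group actions*, Ann. Sci. ÉNS 57 (2024).
- [Fa] R. Fang, *A note on higher topological Hochschild homology*, arXiv:2603.10507.
- [Ha] J. Hahn, *On the Bousfield classes of $H_\infty$-ring spectra*, arXiv:1612.04386.
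- [HHR] M. Hill, M. Hopkins, D. Ravenel, *On the nonexistence of elements of Kervaire invariant one*, Ann. of Math. 184 (2016).
- [Il] S. Illman, *The equivariant triangulation theorem for actions of compact Lie groups*, Math. Ann. 262 (1983).
- [LMMT] M. Land, A. Mathew, L. Meier, G. Tamme, *Purity in chromatically localized algebraic $K$-theory*, J. Amer. Math. Soc. 37 (2024).
- [L1] J. Lurie, *Rotation invariance in algebraic $K$-theory*, preprint.
- [L2] J. Lurie, *Elliptic cohomology II: Orientations*, preprint.
- [MNN] A. Mathew, N. Naumann, J. Noel, *On a nilpotence conjecture of J. P. May*, J. Topol. 8 (2015).
- [Na] M. Nakaoka, *Cohomology mod $p$ of symmetric products of spheres*, J. Inst. Polytech. Osaka City Univ. 9 (1958).
- [NS] T. Nikolaus, P. Scholze, *On topological cyclic homology*, Acta Math. 221 (2018).
- [Ro] J. Rognes, *Chromatic redshift*, arXiv:1403.4838.
- [Ve] T. Veen, *Detecting periodic elements in higher topological Hochschild homology*, Geom. Topol. 22 (2018).
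- [Yu] A. Yuan, *Examples of chromatic redshift in algebraic $K$-theory*, J. Eur. Math. Soc. 28 (2026).
- [Z1] J. Zha, *Some chromatic height computations for homotopy fixed points of iterated topological Hochschild homology*, arXiv:2610.33534.
- [Z2] J. Zha, *Chromatic heights of homotopy fixed points of iterated topological Hochschild homology of connective spectra*, arXiv:2611.23819.
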